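\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nt}{{\nu,\theta}}

\begin{document}

\title[Global Regularity for Quasilinear Waves]{Global Regularity for General Quasilinear Wave Equations with Unweighted Data. $(6+1)$ and Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that quasilinear wave systems with arbitrary quadratic derivative non-linearities have global, scattering solutions in $(6+1)$ and higher dimensions whenever the data are small in an ordinary Sobolev space. No weights, angular regularity or null condition are required. In particular, Minkowski space is stable in unweighted Sobolev spaces in these dimensions. We also show that the uniform bound we obtain is false in $(5+1)$ and lower dimensions. The proof carries the outer block method of Tataru and Sterbenz over to the flow of a variable metric.
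\end{abstract}

\maketitle

\section{Introduction}

The goal of this paper is to determine the dimensions in which smallness in a plain Sobolev space controls a quasilinear wave equation for all time. We study systems on $\R^{n+1}$ of the form
\begin{equation}\label{system}
g^{\alpha\beta}(u)\,\partial_\alpha\partial_\beta u=q^{\alpha\beta}(u)(\partial_\alpha u,\partial_\beta u).
\end{equation}
The unknown $u$ is a real vector. The scalars $g^{\alpha\beta}$ and the bilinear maps $q^{\alpha\beta}$ are smooth near $u=0$, and $g(0)$ is the Minkowski metric. Nothing else is assumed. Coefficients which also depend on $\partial u$ are covered, at the cost of one derivative, by taking $(u,\partial u)$ as the unknown. Two examples are the Einstein vacuum equations in wave coordinates and compressible potential flow:
\begin{align}
g^{\alpha\beta}\partial_\alpha\partial_\beta g_{\mu\nu}&=q_{\mu\nu}(g)(\partial g,\partial g),\tag{E}\\
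g^{\alpha\beta}(\partial\phi)\,\partial_\alpha\partial_\beta\phi&=0.\tag{PF}
\end{align}
We prescribe
\begin{equation}\label{data}
u(0)=f_0,\qquad\partial_tu(0)=f_1,
\end{equation}
and ask whether the smallness of $\|(\nabla f_0,f_1)\|_{H^N}$, with $N$ as large as we please, gives a global solution which stays small. This is the norm of the local theory and of the energy method. It implies no rate of decay, in space or in time.

The classical global results all assume more. Those of Klainerman \cite{K80}, Shatah \cite{Sh82} and Klainerman--Ponce \cite{KP} reach $n\geqslant6$ with data that are also small in $L^p$ based spaces, $p<2$. The vector field method \cite{K85} reaches $n\geqslant4$ with weighted norms, and Metcalfe--Sogge \cite{MS} need only translations and rotations. Wang \cite{W} treats radial data of almost critical regularity. For recent work on special classes of equations, with angular regularity or weakly decaying data, see \cite{ZZ}, \cite{GLY} and the work of Hou and Yin cited in the latter. The stability theorems for Minkowski space \cite{CK,LR,CCL} also use weights. Stability under unweighted Sobolev assumptions, even at arbitrarily high regularity, is discussed as an open question in $(3+1)$ dimensions in \cite[\S1.4]{SW}. We know of no earlier answer in any dimension, either for (E) or for general systems \eqref{system}.

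Much more is known when $g$ is constant. Building on Tataru \cite{T}, Sterbenz \cite{S} proved global existence and scattering for generic quadratic semilinear equations with small critical Besov data when $n\geqslant6$. The key idea is to sort the interaction of a low frequency and a high frequency by the angle $\theta$ between them. If the low frequency factor lies close to the light cone, one divides by the resonance function, which has size $\theta^2$, and pays with the gain in the Strichartz estimate on a sector. If it lies far from the cone, one places it in an \emph{outer block} norm of $L^1(L^\infty)$ type, which the equation reproduces.

For \eqref{system} this argument loses a derivative. The energy method loses none, but it needs $\partial g\in L^1(L^\infty)$, and a free wave with $H^N$ data is only in $L^2(L^\infty)$. We therefore carry out the division along the true flow of the metric. The difficulty is that this flow bends rays, and a ray which turns by the angle $\theta$ comes into resonance with a new sector. We show that, apart from an oscillating error, the direction of propagation has bounded variation. A ray then meets about $\theta^{-1}$ sectors. Each contributes $\theta^{(n-5)/2}$ times its share of the $L^2$ norm, so the total is $\theta^{(n-6)/2}$. When $n=6$ we sum over $\theta$ by means of a square function form of the sector Strichartz estimate.

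Apart from \cite{T,S}, we borrow the paradifferential calculus of Bony (see \cite{M}), normal forms \cite{Sh85}, functions of bounded $2$-variation (see \cite{HHK}), and a version of Peller's commutator estimate \cite{P}. Our main result is the following.

\begin{thm}[Global existence and scattering]\label{main}
Let $n\geqslant6$ and let $N\geqslant n+10$ be an integer. For each system \eqref{system} there are $\epsilon_0,C>0$ with the following property. If $f_0\in L^{\frac{2n}{n-2}}$ and
\[
\epsilon:=\|(\nabla f_0,f_1)\|_{H^N}\leqslant\epsilon_0,
\]
then \eqref{system}--\eqref{data} has a unique global solution with $\partial u\in C(\R;H^N)$, and
\begin{equation}\label{bound}
\|\partial u\|_{L^\infty(H^N)}+\|u\|_{L^2(W^{2,\infty})}\leqslant C\epsilon .
\end{equation}
Moreover, there are free waves $u^\pm$ such that $\|\partial(u-u^\pm)(t)\|_{H^s}\to0$ as $t\to\pm\infty$, for every $s<N$.
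\end{thm}

\begin{thm}[Unweighted stability of Minkowski space]\label{einstein}
Let $n,N$ be as above. Let $(\bar g,k)$ be a smooth solution of the vacuum constraint equations on $\R^n$ with $\bar g_{ij}-\delta_{ij}\in L^{\frac{2n}{n-2}}$ and with $\epsilon=\|(\nabla\bar g,k)\|_{H^N}$ sufficiently small. Then these data have a causally geodesically complete vacuum development $(\R^{n+1},g)$. In wave coordinates $\|\partial g\|_{L^\infty(H^N)}\lesssim\epsilon$, and $g(t)$ tends uniformly to the Minkowski metric as $|t|\to\infty$.
\end{thm}

The count made above is sharp, and so is the range of dimensions in \eqref{bound}.

\begin{thm}[Failure in lower dimensions]\label{counter}
Let $2\leqslant n\leqslant5$, let $N\geqslant0$ be an integer, and consider the system
\begin{equation}\label{bad}
\Box u_1=\Box u_2=0,\qquad\partial_t^2u_3-(1+u_1^2)^2\Delta u_3=2\,\partial_tu_2\,\partial_tu_3 .
\end{equation}
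For all $\epsilon,A>0$ there are data in $H^\infty$ with $\|(\nabla f_0,f_1)\|_{H^N}\leqslant\epsilon$ whose solution satisfies $\|\partial u(T)\|_{H^N}\geqslant A$ at some time $T$.
\end{thm}

Theorem \ref{counter} concerns growth of norms and not blowup, since \eqref{bad} is triangular. It says nothing about equations with special structure, and the analogue of Theorem \ref{einstein} for $3\leqslant n\leqslant5$ is left open. We have not tried to optimize $N$.

\section{Preliminary Notation}

Implicit constants may depend on $n$, $N$ and the system, but never on the length of a time interval. Until Section \ref{s:counter} we assume $n\geqslant6$, $N\geqslant n+10$, and we put $N_0=N-5$. We write $D=-i\nabla$, $\jb{\xi}=(1+|\xi|^2)^{1/2}$ and $\omega(\xi)=\xi/|\xi|$. Frequencies $\nu,\lambda$ run over $2^{\mathbb Z}$, and angles $\theta$ over $1,\frac12,\frac14,\dots$. The Littlewood--Paley projection $P_\nu$ is supported in $\nu/2\leqslant|\xi|\leqslant2\nu$. The \emph{spectrum} of a function is the support of its Fourier transform. The bounded operators on $L^2(\R^n)$ are denoted by $\cB$, and their norm by $\|\cdot\|$. Integrals of operators are taken in the strong sense.

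After division by $-g^{00}$, the system reads
\begin{equation}\label{eq}
\partial_t^2u-\Delta u=F:=h^{j\alpha}(u)\partial_j\partial_\alpha u+q^{\alpha\beta}(u)(\partial_\alpha u,\partial_\beta u),\qquad h(0)=0,
\end{equation}
with a new $q$, where $j$ is a spatial index. We set
\[
w=w_+=\partial_tu+i|D|u,\qquad w_-=\overline w,\qquad \cI f(t)=\int_0^te^{i(t-s)|D|}f(s)\,ds,
\]
so that $(\partial_t\mp i|D|)w_\pm=F$.

For a symbol $m(\eta,\xi)$ supported in $|\eta|\leqslant|\xi|/100$ we define
\[
\Op(m,a)v=(2\pi)^{-2n}\iint e^{ix\cdot(\xi+\eta)}m(\eta,\xi)\widehat a(\eta)\widehat v(\xi)\,d\eta\,d\xi .
\]
If $|\partial^\gamma m|\lesssim|\xi|^{-|\gamma|}$ for all $\gamma$, the Coifman--Meyer theorem \cite{CM} gives $\|\Op(m,a)\|\lesssim\|a\|_{L^\infty}$.

Let $\chi_0(\eta,\xi)$ be an even smooth cutoff, homogeneous of degree zero, which equals $1$ for $|\eta|\leqslant|\xi|/400$ and vanishes for $|\eta|\geqslant|\xi|/200$. Let $\psi(\xi)$ be a smooth radial cutoff which vanishes for $|\xi|\leqslant1$ and equals $1$ for $|\xi|\geqslant2$. The paradifferential operator with symbol $c(x)p(\xi)$ is $T_{cp}=\Op(\chi_0\psi p,c)$. A general homogeneous symbol is a rapidly convergent sum of such products, by expansion in spherical harmonics. We use one fact from the symbolic calculus \cite[Ch.~6]{M}. If $a(u,\xi)$ and $a'(u,\xi)$ are smooth, vanish at $u=0$, and are homogeneous in $\xi$ of degrees adding up to $1$, then for small $u=u(x)$,
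\begin{equation}\label{calculus}
\|T_aT_{a'}-T_{aa'}\|\lesssim\|u\|_{W^{1,\infty}}^2 .
\end{equation}

\section{Multipliers and Function Spaces}

Let $Q_{<d}$ be the multiplier in time with symbol $\varphi(\tau/d)$, where $\varphi$ is an even bump equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Its kernel is denoted by $\phi_d$, and $Q_{\geqslant d}=1-Q_{<d}$. The corresponding cutoffs in the distance to the cone are $C_{<d}=e^{it|D|}Q_{<d}e^{-it|D|}$ and $C_{\geqslant d}=1-C_{<d}$. On $w_-$ they are defined by complex conjugation. Whenever a pair $(\nt)$ is present, we abbreviate
\[
d=d_\nt=\nu\theta^2/100,\qquad C^\nt=C_{<4d}-C_{<d}\quad(\theta<1),\qquad C^{\nu,1}=C_{\geqslant d}.
\]

Fix $\chi,\widetilde\chi\in C_c^\infty(\R^n)$ such that $\sum_{k\in\mathbb Z^n}\chi(\cdot-k)=1$ and $\widetilde\chi=1$ within distance $2$ of the support of $\chi$. For $\Omega\in\theta\mathbb Z^n$ put $\chi_\theta^\Omega(\xi)=\chi((\omega(\xi)-\Omega)/\theta)$, and define $\widetilde\chi_\theta^\Omega$ in the same way. We write
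\[
|f|_\theta=\sup_\Omega\|\chi_\theta^\Omega(D)f\|_{L^\infty}.
\]
A symbol is \emph{adapted to $(\nt)$} if it is supported where $|\xi|\sim\nu$ in a cone of aperture $O(\theta)$, and is smooth at scale $\nu$ along the axis and at scale $\nu\theta$ across it.

\begin{lem}[Multiplier bounds]\label{kernel}
If $a$ is adapted to $(\nt)$, the kernel $K_t$ of $e^{it|D|}a(D)$ satisfies
\[
\|K_t\|_{L^1}\lesssim\jb{\nu\theta^2t}^{n+1},\qquad\|K_t\|_{L^\infty}\lesssim\nu^n\theta^{n-1}\jb{\nu\theta^2t}^{-\frac{n-1}2}.
\]
\end{lem}

\begin{proof}
After a finite partition and a rotation, the cone is a narrow one about the $\xi_1$ axis. Put $\xi=\nu(\zeta_1,\theta\zeta')$. Then $|\xi|-\xi_1=\nu\theta^2\Phi_\theta(\zeta)$, where $\Phi_\theta$ is uniformly smooth and has a uniformly non-degenerate Hessian in $\zeta'$. The first bound follows by integration by parts, and the second by stationary phase.
\end{proof}

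In particular $\|a(D)P_\nu f\|_{L^\infty}\lesssim|P_\nu f|_\theta$ for such symbols, and $|P_\nu f|_{\theta/2}\lesssim|P_\nu f|_\theta$.

For functions of time with values in a Banach space $E$ we use two norms. The first is
\[
\|z\|_{V(E)}=\sup_t\|z(t)\|+\sup_{t_0<t_1<\cdots}\Big(\sum_k\|z(t_{k+1})-z(t_k)\|^2\Big)^{1/2}.
\]
The second is
\[
\|f\|_{\cN(E)}=\inf\Big\{\|r\|_{L^1}+\sum_jd_j^{-1/2}\|f_j\|_{L^2}\Big\}.
\]
The infimum is over decompositions $f=r+\sum f_j$ in which the series converges absolutely in $L^2$ and $f_j$ has spectrum in $|\tau|\geqslant d_j>0$.

\begin{lem}[Structure of $V$ and $\cN$]\label{time}
Let $I$ be an interval.
\begin{enumerate}
\item $\|1_Iz\|_V\lesssim\|z\|_V$ and $\|Q_{\geqslant d}z\|_{L^2}\lesssim d^{-1/2}\|z\|_V$.
\item $\|\int_0^tf\|_V\lesssim\|f\|_{\cN}$.
\item If $E$ is a Hilbert space, then $\int_0^tf=\int\mu_y(t)\,v_y\,dy$, with scalar functions $|\mu_y|\leqslant2$ and vectors $v_y$ such that $\int\|v_y\|\,dy\lesssim\|f\|_{\cN}$.
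\item $\|fz\|_{\cN(L^2)}\lesssim\|f\|_{\cN(\cB)}\|z\|_{V(L^2)}$.
\item $\|[Q_{<d},1_I]f\|_{L^1}\lesssim d^{-1/2}\|f\|_{L^2}$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim in (1) is clear. Splitting the line into progressions of step $L$ gives $\|z(\cdot+L)-z\|_{L^2}\leqslant|L|^{1/2}\|z\|_V$, and integration against $\phi_d(L)$ gives the second.

Both (2) and (3) are immediate for $f\in L^1$. Let $f\in L^2$ have spectrum in $|\tau|\geqslant d$, and let $G=\partial_t^{-1}f$, so that $\|G\|_{L^2}\lesssim d^{-1}\|f\|_{L^2}$. For $s<t$,
\[
\|G(t)-G(s)\|^2\lesssim\int_s^t\big(d^{-1}\|f\|^2+d\|G\|^2\big).
\]
This is Cauchy--Schwarz if $t-s\leqslant1/d$, and the Sobolev inequality otherwise. Summing over disjoint intervals proves (2). For (3), write $\int_0^tf=\frac1{2\pi}\int(e^{it\tau}-1)(i\tau)^{-1}\widehat f(\tau)\,d\tau$ and use Plancherel's theorem.

For (4), the product $f_jQ_{<d_j/4}z$ has spectrum in $|\tau|\geqslant d_j/2$, while $f_jQ_{\geqslant d_j/4}z$ is in $L^1$ by (1). For (5), the kernel $\phi_d(t-s)(1_I(s)-1_I(t))$ has $L^1_t$ norm $O(\jb{d\operatorname{dist}(s,\partial I)}^{-2})$.
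\end{proof}

Our version of the outer block norm of \cite{T,S} is
\[
\|w\|_Z=\sum_\nt\frac{\jb\nu}{\nu}\big\|\,|P_\nu C^\nt w|_\theta\big\|_{L^1_t}.
\]
It vanishes on free waves.

\begin{lem}[Outer block estimates]\label{outer}
One has $\|\cI f\|_Z\lesssim\|f\|_{L^1(H^{N_0})}$. If $f\in L^2(L^2)$ has spectrum where $|\xi|\sim\lambda$ and $|\tau-|\xi||\sim d'\lesssim\lambda$, then
\[
\|\cI f\|_Z\lesssim\frac{\jb\lambda}{\lambda d'}\|f\|_{L^1(L^\infty)}.
\]
\end{lem}

\begin{proof}
We have $C^\nt\cI f(t)=\int k(s)e^{is|D|}f(t-s)\,ds$, where $|k(s)|\lesssim\jb{ds}^{-M}$ for every $M$. Lemma \ref{kernel} and Bernstein's inequality give
\[
\big\|\,|P_\nu C^\nt\cI f|_\theta\big\|_{L^1}\lesssim\frac1{\nu\theta^2}\min\Big\{\|f\|_{L^1(L^\infty)},\ \nu^{\frac n2}\theta^{\frac{n-1}2}\|P_\nu f\|_{L^1(L^2)}\Big\}.
\]
The second alternative can be summed because $n>5$. In the localized case only the $O(1)$ terms with $\nu\sim\lambda$ and $\nu\theta^2\sim d'$ are present, and we use the first.
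\end{proof}

\section{Strichartz Estimates}

The first two estimates below are standard. The third is what allows us to include $n=6$.

\begin{lem}[Local Strichartz estimates]\label{str}
Let $v=e^{it|D|}P_\nu f$. Then
\begin{align}
\|v\|_{L^2(L^4)}&\lesssim\nu^{\frac{n-2}4}\|f\|_{L^2},\label{s1}\\
\sum_\Omega\|\chi^\Omega_\theta(D)v\|^2_{L^2(L^\infty)}&\lesssim\nu^{n-1}\theta^{n-3}\|f\|^2_{L^2},\label{s2}\\
\sum_\theta\theta^{3-n}\big\|\,|v|_\theta\big\|^2_{L^2_t}&\lesssim\nu^{n-1}\|f\|^2_{L^2}.\label{s3}
\end{align}
\end{lem}

\begin{proof}
Rescale to $\nu=1$. The $L^{4/3}\to L^4$ norm of $e^{it|D|}P_1^2$ is $O(\jb t^{-(n-1)/4})$. This is integrable, so \eqref{s1} follows from the $TT^*$ argument.

For \eqref{s3}, linearize the supremum by choosing a sector $\Omega(\theta,t)$ and a point $x(\theta,t)$. The product of two sector cutoffs at angles $\theta\leqslant\theta'$ is adapted to the smaller one. By Lemma \ref{kernel}, the $TT^*$ kernel between $(\theta,t)$ and $(\theta',t')$ is at most
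\[
C(\theta\theta')^{-\frac{n-3}2}\theta^{n-1}\jb{\theta^2(t-t')}^{-\frac{n-1}2},
\]
whatever the choices. Its integral in either time variable is $O((\theta/\theta')^{(n-3)/2})$, and Schur's test applies. Finally, \eqref{s2} follows by applying one term of \eqref{s3} to each $\widetilde\chi^\Omega_\theta(D)f$.
\end{proof}

\section{Inductive Estimates I}

Let $u$ solve \eqref{eq} on $[0,T]$, with $\partial u\in C([0,T];H^k)$ for all $k$. Write $1_T=1_{[0,T]}$, and extend $w$ to all times as a free wave outside $[0,T]$:
\[
w=e^{it|D|}w(0)+\cI(1_TF).
\]
Define
\[
X(T)=\|w\|_{L^\infty(H^N)}+\|e^{-it|D|}1_TF\|_{\cN(H^{N_0})}+\|w\|_Z .
\]

\begin{thm}[The quasilinear division problem]\label{boot}
If $X(T)\leqslant\delta$ and $\delta$ is sufficiently small, then
\begin{align}
\|e^{-it|D|}1_TF\|_{\cN(H^{N_0})}+\|w\|_Z&\lesssim\delta^2,\label{low}\\
\|w\|_{L^\infty(H^N)}&\lesssim\|w(0)\|_{H^N}+\delta^2.\label{top}
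\end{align}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{boot}]
The classical local theory \cite{HKM} provides existence, uniqueness, continuous dependence and persistence of regularity. The solution continues as long as $\|\partial u\|_{H^N}$ stays small. It is therefore enough to prove uniform bounds for mollified data and $t\geqslant0$.

The last two terms of $X(T)$ are seminorms of $1_TF$ dominated by its $L^1(H^{N_0})$ norm. Hence $X$ is finite and continuous, with $X(0)\lesssim\epsilon$. By Theorem \ref{boot} and a continuity argument, $X(T)\lesssim\epsilon$ for all $T$. Together with \eqref{bL2} below, this gives \eqref{bound}.

By Lemma \ref{time}(2), $e^{-it|D|}w$ has $2$-variation $O(\epsilon)$ in $H^{N_0}$ on $[0,\infty)$, a bound which survives the removal of the mollification. It therefore has a limit in $H^{N_0}$ as $t\to\infty$. Interpolation with \eqref{bound} gives convergence in $H^s$ for $s<N$.
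\end{proof}

From now on we assume that $X(T)\leqslant\delta$. By Lemma \ref{time}(3), $w$ is a superposition of free waves multiplied by bounded functions of time, of total size $O(\delta)$ in $H^{N_0}$. The operators $1_T$ and $C_{<d}$ only change these bounded functions. By Minkowski's inequality, Lemma \ref{str} therefore holds for $P_\nu w$, $P_\nu C_{<d}w$ and $P_\nu C_{<d}1_Tw$, with $\|f\|_{L^2}$ replaced by $\delta\jb\nu^{-N_0}$. This remains true when $d$ depends on $\theta$. Put
\[
b(t)=\sum_\nu\frac{\jb\nu^3}{\nu}\|P_\nu w(t)\|_{L^\infty}+\|w(t)\|_{W^{1,4}},\qquad
\beta_\nt(t)=\frac{\jb\nu}\nu|P_\nu C_{<d}w(t)|_\theta .
\]
On $[0,T]$ we have $\|u\|_{W^{3,\infty}}+\|\partial_tu\|_{W^{2,\infty}}\lesssim b$, and
\begin{equation}\label{bL2}
\|b\|_{L^2}+\|b\|_{L^\infty}\lesssim\delta .
\end{equation}
Thus terms of size $O(b^2)$ are integrable in time.

Write $\|\beta_\nt\|_{L^2}=\theta^{3/2}\gamma_\nt$ and $\gamma_\nu=(\sum_\theta\gamma_\nt^2)^{1/2}$. Since $n\geqslant6$, \eqref{s3} gives $\gamma_\nu\lesssim\delta\nu^{(n-3)/2}\jb\nu^{1-N_0}$. Consequently
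\begin{equation}\label{gamma}
\sum_\nu\frac{\jb\nu^2}\nu\gamma_\nu\lesssim\delta,\qquad\sum_\nt(1+d^{-5/8})\|\beta_\nt\|_{L^2}\lesssim\delta .
\end{equation}
The Moser and H\"older inequalities give
\begin{equation}\label{moser}
\|F\|_{H^{N-1}}\lesssim\delta b,\qquad\|F\|_{L^4}+\|F\|_{W^{1,\infty}}\lesssim b^2 .
\end{equation}

Call $B(t)$ \emph{admissible} if it is a matrix of finite sums of operators $\Op(m,w_\iota(t))$. Here $\iota=\pm$, the symbol $w_\iota$ stands for any one component, and
\begin{equation}\label{adm}
|\partial_\eta^\alpha\partial_\xi^\gamma m|\lesssim\frac{\jb\eta}{|\eta|}\,\frac{|\xi|}{\jb\xi}\,|\eta|^{-|\alpha|}|\xi|^{-|\gamma|}.
\end{equation}
The weight in \eqref{adm} is at least $1$ on the support of $m$. So paraproducts of order zero with coefficient $\partial u$ are admissible. So are those with coefficient $u$, if they are supported in $|\xi|\gtrsim1$.

For $\nu/2\leqslant|\eta|\leqslant2\nu$, a Fourier series in $\eta$ gives
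\begin{equation}\label{series}
m(\eta,\xi)=\frac{\jb\nu}\nu\sum_{k\in\mathbb Z^n}e^{ik\cdot\eta/2\nu}p_k(\xi).
\end{equation}
The $p_k$ are supported in $|\xi|\geqslant25\nu$, and $|\xi|^{|\gamma|}|\partial^\gamma p_k|$ decays rapidly in $k$. In particular
\begin{equation}\label{opnorm}
\|\Op(m,a)\|\lesssim\sum_\nu\frac{\jb\nu}\nu\|P_\nu a\|_{L^\infty},\qquad\|B(t)\|\lesssim b(t).
\end{equation}
None of this uses the factor $|\xi|/\jb\xi$ in \eqref{adm}.

We first remove the $High\times High$ and the cubic interactions.

\begin{lem}[Splitting of the non-linearity]\label{split}
On $[0,T]$ there are admissible operators $B_\pm,B'_\pm$ such that
\begin{align}
F&=\sum_\pm B_\pm\jb Dw_\pm+f,&\|f\|_{L^1(H^{N-1})}&\lesssim\delta^2,\label{F1}\\
F&=T_{h^{j\alpha}(u)}\partial_j\partial_\alpha u+\sum_\pm B'_\pm w_\pm+f',&\|f'\|_{L^1(H^N)}&\lesssim\delta^2.\label{F2}
\end{align}
\end{lem}

\begin{proof}
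The quadratic part of $F$ is a sum of bilinear multipliers in $w_\pm$. Their symbols have size $1$, $|\xi|/|\eta|$ or $|\eta|/|\xi|$. Split them using $\chi_0(\eta,\xi)$, $\chi_0(\xi,\eta)$ and the remainder.

In the remainder the two frequencies are comparable. By \eqref{s1} its $L^1(H^N)$ norm is at most
\[
C\delta^2\sum_\lambda\jb\lambda^{N-2N_0}\lambda^{\frac{n-2}2}\lesssim\delta^2 .
\]
In the other two parts let $\eta$ denote the lower frequency. Symbols of size $1$ or $|\eta|/|\xi|$ are admissible. A symbol of size $|\xi|/|\eta|$ comes from $h'(0)u\,\partial_j\partial_\alpha u$. It becomes admissible after division by $\jb\xi$, or after multiplication by $1-\psi(\xi)$.

Let $h_2(u)=h(u)-h'(0)u$. Then $\|h_2\|_{L^\infty}\lesssim b^2$ and $\|\nabla h_2\|_{H^{N-1}}\lesssim\delta b$. The standard product and paraproduct estimates give
\[
\|h_2\,\nabla\partial u\|_{H^{N-1}}+\|(h_2-T_{h_2})\nabla\partial u\|_{H^N}+\|(q(u)-q(0))(\partial u,\partial u)\|_{H^N}\lesssim\delta b^2.
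\]
By \eqref{bL2}, this accounts for the cubic terms in both formulas.
\end{proof}

\section{Interlude: An Angular Decomposition}

A \emph{sector operator at $(\nt)$} is an operator
\[
\cT=\sum_\Omega a_\Omega(x)\,p(D)\,\widetilde\chi^\Omega_\theta(D)
\]
of the following kind. Each $a_\Omega$ has spectrum in $\{|\eta|\leqslant2\nu\}\cap\pm\operatorname{supp}\chi^\Omega_\theta$. The symbol $p$ is supported in $|\xi|\geqslant25\nu$, and $|\xi|^{|\gamma|}|\partial^\gamma p|\leqslant1$ for $|\gamma|\leqslant n+2$. The \emph{size} of $\cT$ is $\sup_\Omega\|a_\Omega\|_{L^\infty}$.

The output of the term $\Omega$ has spectrum in $|\xi|\geqslant23\nu$, in directions within $O(\theta)$ of $\Omega$. Also, $\cT$ changes $|\xi|$ by a bounded factor. By almost orthogonality, the norm of $\cT$ on any $H^s$ is at most a constant times its size.

\begin{lem}[Decomposition of admissible operators]\label{decomp}
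Every admissible operator can be written as $B=R+\sum_\nt B_\nt$, where:
\begin{enumerate}
\item $\int\|R(t)\|_{H^s\to H^s}\,dt\lesssim_s\delta$.
\item The entries of $B_\nt(t)$ are sums of sector operators at $(\nt)$ and at $(\nu,\theta/2)$, whose sizes add up to $O(\beta_\nt(t))$.
\item The function $e^{-it|D|}B_\nt(t)e^{it|D|}$ has spectrum in $10d\leqslant|\tau|\leqslant\min\{Cd,5\nu\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B=\Op(m,w_\iota)$, and put
\[
\Gamma_\theta(\eta,\xi)=\sum_\Omega\chi^\Omega_\theta(\iota\eta)\,\widetilde\chi_\theta^\Omega(\xi).
\]
Then $\Gamma_1\equiv1$, and $\Gamma_\theta-\Gamma_{\theta/2}$ is supported where $\theta\leqslant|\iota\omega(\eta)-\omega(\xi)|\leqslant C\theta$. Define
\begin{align*}
B_\nt&=\Op\big(m(\Gamma_\theta-\Gamma_{\theta/2}),P_\nu C_{<d}w_\iota\big),\\
R&=\sum_\nt\Op\big(m\Gamma_\theta,P_\nu C^\nt w_\iota\big).
\end{align*}
The identity $B=R+\sum B_\nt$ is a summation by parts in $\theta$. The boundary term tends to zero as $\theta\to0$, by Bernstein's inequality. The expansion \eqref{series} gives (2). It also bounds the integral in (1) by $C\|w\|_Z$.

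For (3), we have
\[
\iota|\eta|+|\xi|-|\xi+\eta|=\frac{\iota\,|\eta|\,|\xi|\,|\iota\omega(\eta)-\omega(\xi)|^2}{\iota|\eta|+|\xi|+|\xi+\eta|}.
\]
On the support in question, the modulus of this expression lies between $\nu\theta^2/5$ and $\min\{C\nu\theta^2,4\nu\}$. The time frequency in (3) differs from it by at most $2d$.
\end{proof}

\section{Inductive Estimates II: The $Low\times High\Rightarrow High$ Interaction}

Here we follow the scheme of \cite{S}. The derivative lost in \eqref{F1} is recovered by interpolation with the energy norm.

\begin{proof}[Proof of \eqref{low}]
The error in \eqref{F1} is acceptable by Lemma \ref{outer}. The terms containing $w_-$ as the high frequency factor are conjugates of terms containing $w$. It therefore suffices to estimate the contributions of $f$ and $\overline f$, where $f=B\jb Dw'$, $w'=1_Tw$, and $B$ is admissible. Write
\[
f=R\jb Dw'+\sum_\nt B_\nt\jb DC_{\geqslant d}w'+\sum_\nt f_\nt,\qquad f_\nt=B_\nt\jb DC_{<d}w'.
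\]

The first term is $O(\delta^2)$ in $L^1(H^{N_0})$. For the second, Lemma \ref{time}(1)--(2) gives
\[
\|C_{\geqslant d}w'\|_{L^2(H^{N_0})}\lesssim\delta d^{-1/2}.
\]
The time derivative of $e^{-it|D|}w'$ consists of $e^{-it|D|}1_TF$ and two jumps. By \eqref{moser},
\[
\|C_{\geqslant d}w'\|_{L^2(H^{N-1})}\lesssim\delta(d^{-1}+d^{-1/2}).
\]
Since $N-1=N_0+4$, interpolation yields
\[
\|C_{\geqslant d}w'\|_{L^2(H^{N_0+1})}\lesssim\delta(d^{-5/8}+d^{-1/2}).
\]
By \eqref{gamma}, the second term is also $O(\delta^2)$ in $L^1(H^{N_0})$. These two terms and their conjugates are thus acceptable in both norms.

By Lemma \ref{decomp}(3), the spectrum of $f_\nt$ lies where
\[
|\xi|\geqslant23\nu,\qquad8d\leqslant|\tau-|\xi||\leqslant\min\{Cd,6\nu\}.
\]
That of $\overline{f_\nt}$ therefore lies where $|\tau-|\xi||\sim|\xi|\gtrsim d$. In either case the contribution to the $\cN(H^{N_0})$ norm is at most $Cd^{-1/2}\|\beta_\nt\|_{L^2}\,\delta$. These sum to $O(\delta^2)$.

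For the $Z$ norm, let $f_{\nt,\lambda}$ be the part of $f_\nt$ coming from $P_\lambda w'$. We use \eqref{series}, Cauchy--Schwarz in $\Omega$, and \eqref{s2} for both factors, and obtain
\[
\|f_{\nt,\lambda}\|_{L^1(L^\infty)}\lesssim\delta^2\theta^{n-3}\,\nu^{\frac{n-3}2}\jb\nu^{1-N_0}\,\lambda^{\frac{n-1}2}\jb\lambda^{1-N_0}.
\]
By Lemma \ref{outer}, this term and its conjugate contribute at most
\[
C\delta^2\theta^{n-5}\,\nu^{\frac{n-5}2}\jb\nu^{1-N_0}\,\lambda^{\frac{n-3}2}\jb\lambda^{2-N_0}.
\]
This is summable in $\theta$, $\nu$ and $\lambda$.
\end{proof}

\section{Inductive Estimates III: The Energy}\label{s:energy}

It remains to prove \eqref{top}, where no derivative can be lost. Let
\[
(Y_1,\dots,Y_{2n+1})=\big(\omega_1(D),\dots,\omega_n(D),\ \log|D|,\ x_1,\dots,x_n\big).
\]
For operators depending on $t\in[0,T]$, write $P\equiv P'$ if $P-P'$ is the sum of an admissible operator and an operator of norm $O(b(t)^2)$.

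\begin{prop}[Division along the perturbed flow]\label{avg}
Let $\cH(t)$, $t\in[0,T]$, be bounded, self-adjoint and strongly continuous. Suppose that it vanishes on frequencies outside some compact annulus, and that $[Y_j,\cH]\equiv0$ for all $j$. Let $U(t,s)$ be the unitary propagator of $\partial_t-i(|D|+1_T\cH)$. Then for every admissible $B$,
\[
\big\|1_T\,U(0,t)B(t)U(t,0)\big\|_{\cN(\cB)}\lesssim\delta .
\]
The constant does not depend on the annulus or on $\|\cH\|$.
\end{prop}

We prove this in the next section.

\begin{proof}[Proof of \eqref{top}]
\emph{Step 1: Calculus.} Let $a(u,\xi)$ be smooth, homogeneous in $\xi$, and zero at $u=0$. If it has degree $0$, then
\begin{equation}\label{c0}
T_a\equiv0,\qquad T_{\partial_ta}\equiv0,\qquad[|D|,T_a]\equiv0.
\end{equation}
If it has degree $1$, then
\begin{equation}\label{c1}
\jb D^NT_a\jb D^{-N}\equiv T_a,\qquad T_a^*\equiv T_{a^*},\qquad[Y_j,T_a]\equiv0.
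\end{equation}
To see this, expand $a$ in spherical harmonics. The commutator with $x_j$ differentiates the symbol in $\xi_j$. The other commutators and differences have symbols which vanish at $\eta=0$, and so contain a factor of $\eta$. Thus each expression is a rapidly convergent sum of terms $\Op(m,c(u))$ and $\Op(m,\partial(c(u)))$, where $c(0)=0$ and $m$ is a Coifman--Meyer symbol supported in $|\xi|\geqslant1/2$. The part linear in $u$ is admissible, and the rest has norm $O(b^2)$.

\emph{Step 2: Diagonalization.} In what follows $B$ denotes various admissible operators, and $f$ denotes various functions with $\|f\|_{L^1([0,T];L^2)}\lesssim\delta^2$. Let $v'=\jb D^N(w_+,w_-)$ and $J=\operatorname{diag}(1,-1)$. By \eqref{F2} and \eqref{c1},
\[
\partial_tv'=i(J|D|+T_A)v'+Bv'+f,
\]
where $A(u,\xi)$ is a real $2\times2$ matrix of degree one with $A(0,\xi)=0$.

For small $u$ the eigenvalues of $J|\xi|+A$ are real and distinct. Hence there are a matrix $S$ of degree zero and a real matrix $a=\operatorname{diag}(a_+,a_-)$ of degree one, both smooth and zero at $u=0$, such that
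\[
(I+S)(J|\xi|+A)=(J|\xi|+a)(I+S).
\]
By \eqref{calculus} and \eqref{c0},
\[
(I+T_S)(J|D|+T_A)\equiv(J|D|+T_a)(I+T_S).
\]
The product of $T_S$ with an admissible operator has norm $O(b^2)$. Thus $v''=(I+T_S)v'$ solves
\[
\partial_tv''=i(J|D|+T_a)v''+Bv''+f .
\]

\emph{Step 3: Decoupling.} The equation for $v''_+$ contains terms $\Op(m,w_\iota)v''_-$. For each of them put
\[
m'=\frac{m}{i(\iota|\eta|-|\xi|-|\xi+\eta|)},
\]
and let $M$ be the sum of the operators $\Op(m',w_\iota)$. The symbol $m'\jb\xi$ obeys \eqref{adm} without the factor $|\xi|/\jb\xi$. By \eqref{opnorm} and \eqref{moser},
\[
\|M\jb D\|+\|\jb DM\|\lesssim b,\qquad\|\Op(m',F)\|\lesssim b^2 .
\]
In the last bound, the frequencies $\nu\leqslant1$ of $F$ are summed using $\|P_\nu F\|_{L^\infty}\lesssim\nu^{n/4}\|F\|_{L^4}$. By the choice of $m'$,
\[
(\partial_t-i|D|)(Mv''_-)=\sum\Op(m,w_\iota)v''_-+\sum\Op(m',F)v''_-+M(\partial_t+i|D|)v_-''.
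\]
The last two terms are of type $f$, and so is $T_{a_+}Mv''_-$. Hence $v=v''_+-Mv''_-$ satisfies
\begin{equation}\label{veq}
\partial_tv=i(|D|+\cH)v+Bv+f,\qquad\|v-\jb D^Nw\|_{L^\infty(L^2)}\lesssim\delta^2,
\end{equation}
with $\cH=\frac12(T_{a_+}+T_{a_+}^*)$.

Since $v\in C([0,T];H^1)$, equation \eqref{veq} remains true if we replace $\cH$ by $P_{\leqslant\lambda}\cH P_{\leqslant\lambda}$ with $\lambda$ large enough. The argument of Step 1 shows that this operator satisfies the hypotheses of Proposition \ref{avg}, uniformly in $\lambda$.

\emph{Step 4: Conclusion.} Let $z(t)=U(0,t)v(t)$ on $[0,T]$, extended by constants. Then $\|z\|_V<\infty$, and
\[
\partial_tz=1_T\,U(0,t)BU(t,0)\,z+1_T\,U(0,t)f .
\]
Proposition \ref{avg} and Lemma \ref{time}(2), (4) give $\|z\|_V\lesssim\|v(0)\|_{L^2}+\delta\|z\|_V+\delta^2$. We absorb the middle term. Since $U$ is unitary, \eqref{top} follows.
\end{proof}

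\section{Inductive Estimates IV: Division Along the Perturbed Flow}

We now prove Proposition \ref{avg}. Write $\widetilde A(t)=U(0,t)A(t)U(t,0)$ and $K_j=1_T\,i[Y_j,\cH]$. The departure of the flow from the free one is measured by
\begin{align*}
\Lambda(t,s)&=\sum_{j=1}^{2n+1}\Big\|\int_s^t\widetilde K_j(r)\,dr\Big\|,\\
\overline\Lambda(t,s)^2&=\Lambda(t,s)^2+\frac1{t-s}\int_s^t\big(\Lambda(t,r)^2+\Lambda(r,s)^2\big)\,dr .
\end{align*}
The operators $Y_1,\dots,Y_{n+1}$ commute with $|D|$, so Duhamel's formula gives
\begin{equation}\label{dir}
\|[Y_j,U(t,s)]\|\leqslant\Lambda(t,s),\qquad j\leqslant n+1.
\end{equation}

To pass from the $Y_j$ to functions of them we need a chain rule. Part (2) below is of the type introduced by Peller \cite{P}, and part (1) is a localized form of it.

\begin{lem}[Commutator estimates]\label{comm}
Let $Y$ be a $k$-tuple of commuting self-adjoint operators on a Hilbert space. Let $W$ and the commutators $[Y_j,W]$ be bounded, and put $\kappa=\max_j\|[Y_j,W]\|$.
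\begin{enumerate}
\item Let $a\in L^\infty(\R^k)$ have spectrum in a box $\cR$ centered at the origin. Let $\Pi$ be an orthogonal projection whose range contains $e^{iy\cdot Y}v$ and $e^{iy\cdot Y}v'$ for all $y\in4\cR$. Then
\[
|\langle[a(Y),W]v,v'\rangle|\lesssim\|a\|_{L^\infty}\sup_{y\in2\cR}\|\Pi[y\cdot Y,W]\Pi\|\,\|v\|\,\|v'\|.
\]
\item $\|[a(Y),W]\|\lesssim\|a\|_{C^2}\,\kappa$.
\item If $\zeta\in C_c^\infty(\R^k)$, then $\sum_{l\in\mathbb Z^k}\|[\zeta(Y-l),W]v\|^2\lesssim\kappa^2\|v\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), a linear change of variables makes $\cR$ the unit cube. Choose real Schwartz functions $\zeta,\zeta'$ with spectrum in $2\cR$ such that $\widehat{\zeta\zeta'}=1$ near $\cR$. Write $\zeta_l=\zeta(Y-l)$ and $\zeta_l'=\zeta'(Y-l)$. Then $a(Y)=\int a(l)\zeta_l\zeta'_l\,dl$, and so
\[
[a(Y),W]=\int a(l)\big(\zeta_l[\zeta'_l,W]+[\zeta_l,W]\zeta'_l\big)\,dl.
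\]
Let $\Pi_0$ project onto the closed span of $e^{iy\cdot Y}v$ and $e^{iy\cdot Y}v'$, $y\in2\cR$. Its range contains $\zeta_lv'$. Moreover $\int\|\zeta_lv'\|^2dl\lesssim\|v'\|^2$, and by Plancherel's theorem in $l$,
\[
\int\|\Pi_0[\zeta'_l,W]v\|^2\,dl\lesssim\sup_{y\in2\cR}\|\Pi_0[e^{iy\cdot Y},W]\Pi_0\|^2\|v\|^2 .
\]
Now use the formula
\[
[e^{iy\cdot Y},W]=i\int_0^1e^{i(1-r)y\cdot Y}[y\cdot Y,W]e^{iry\cdot Y}\,dr.
\]
Between two factors of $\Pi_0$, we may insert $\Pi$ on both sides of the inner commutator. Cauchy--Schwarz in $l$ then bounds the first term, and the second is symmetric to it.

For (2), apply (1) with $\Pi=I$ to the inhomogeneous Littlewood--Paley pieces of $a$. For (3), Parseval's identity expresses the sum as the average over $y\in[0,2\pi]^k$ of $\|[a_y(Y),W]v\|^2$, where $a_y=\sum_le^{il\cdot y}\zeta(\cdot-l)$. These functions are bounded in $C^2$, so (2) applies.
\end{proof}

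\begin{lem}[Deviation of a sector operator]\label{dev}
Let $\cT$ be a sector operator at $(\nt)$ of size at most $1$, and let $L=t-s$. Then
\[
\big\|U(s,t)\cT U(t,s)-e^{-iL|D|}\cT e^{iL|D|}\big\|\lesssim\jb\nu\jb{\nu\theta^2L}\min\big\{1,\theta^{-1}\overline\Lambda(t,s)\big\}.
\]
\end{lem}

\begin{proof}
The left side equals $\|[\cT,W]\|$, where $W=U(t,s)e^{-iL|D|}$. It is trivially $O(1)$, so we may assume $\overline\Lambda\leqslant\theta$.

Write $\cT=\sum_\Omega A'_\Omega a_\Omega A_\Omega$, with $A_\Omega=p(D)\widetilde\chi^\Omega_\theta(D)$. Here $A'_\Omega$ is a multiplier of the same form, with a wider sector and with support in $|\xi|\geqslant20\nu$, whose symbol equals $1$ on the spectrum of the output. Then
\[
[\cT,W]=\sum_\Omega\Big(A'_\Omega a_\Omega[A_\Omega,W]+[A'_\Omega,W]a_\Omega A_\Omega+A'_\Omega[a_\Omega,W]A_\Omega\Big).
\]
The symbol $p$ is a $C^2$ bounded function of $(\omega,\log|\xi|)$. We apply Lemma \ref{comm}(2) to it, and Lemma \ref{comm}(3) with $Y=\omega(D)/\theta$ to the sector cutoff. By \eqref{dir},
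\[
\sum_\Omega\|[A_\Omega,W]v\|^2\lesssim\theta^{-2}\Lambda(t,s)^2\|v\|^2.
\]
The same holds for $A'_\Omega$ and $W^*$. By Cauchy--Schwarz in $\Omega$, the first two sums have norm $O(\Lambda(t,s)/\theta)$.

For the third sum fix $\Omega$, and a unit vector $e$ with $|e-\Omega|\lesssim\theta$. The spectrum of $a_\Omega$ lies in a box $\cR$ on which $|y\cdot e|\leqslant2\nu$ and $|y^\perp|\lesssim\nu\theta$. Let $\Pi$ be the Fourier projection onto $|\omega-e|\leqslant C'\theta$. If $C'$ is large, the translates by $4\cR$ of the supports of $A_\Omega$ and $A'_\Omega$ lie in this cone. Thus Lemma \ref{comm}(1) applies with $Y=x$, and we have to bound $\Pi[y\cdot x,W]\Pi$ for $y\in2\cR$.

Write $\omega$ for $\omega(D)$. Since $[x,|D|]=i\omega$, Duhamel's formula gives
\begin{multline*}
[x_j,W]e^{iL|D|}=-\int_s^tU(t,r)[\omega_j,U(r,s)]\,dr\\
+U(t,0)\Big(\int_s^t\widetilde K_{n+1+j}\,dr\Big)U(0,s).
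\end{multline*}
The last term contributes $O(\nu\Lambda(t,s))$. In the first integrand, $y^\perp$ contributes $O(\nu\theta\Lambda(r,s))$.

For the component along $e$ we use that $\omega$ is a unit vector. With $\pi=\omega-e$ we have $e\cdot\omega=1-\frac12\sum\pi_j^2$, and therefore
\[
[e\cdot\omega,U]=-\frac12\sum_j\big(\pi_j[\omega_j,U]+[\omega_j,U]\pi_j\big).
\]
Now $\|\pi_j\Pi\|\lesssim\theta$, and $\|\Pi U(t,r)\pi_j\|\lesssim\theta+\Lambda(t,r)$ by \eqref{dir}. Altogether,
\begin{align*}
\|\Pi[y\cdot x,W]\Pi\|&\lesssim\nu\Lambda(t,s)+\nu\Big|\int_s^t\big(\theta+\Lambda(t,r)\big)\Lambda(r,s)\,dr\Big|\\
&\lesssim\nu\overline\Lambda+\nu|L|\big(\theta\overline\Lambda+\overline\Lambda^2\big).
\end{align*}
As $\overline\Lambda\leqslant\theta$, this is $O((\nu+\nu\theta^2|L|)\overline\Lambda/\theta)$. Cauchy--Schwarz in $\Omega$ finishes the proof.
\end{proof}

The next lemma counts how often a direction of bounded variation can turn by the angle $\theta$, on all scales at once.

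\begin{lem}[Counting the turns]\label{count}
Let $0\leqslant\rho\in L^1(\R)$ and $L_1>0$. Then
\[
\sum_\theta\theta^3\int\min\Big\{1,\ \theta^{-1}\int_s^{s+L_1\theta^{-2}}\rho\Big\}^2ds\lesssim L_1\|\rho\|_{L^1}.
\]
\end{lem}

\begin{proof}
Let $\mathcal D_\theta$ be the grid of intervals $L_1\theta^{-2}[k,k+1)$, and write $\rho(I)=\int_I\rho$. Each interval $[s,s+L_1\theta^{-2})$ is covered by two members of $\mathcal D_\theta$. So the left side is at most a constant times
\[
L_1\sum_\theta\sum_{I\in\mathcal D_\theta}\rho(I)\min\Big\{\frac{\rho(I)}\theta,\frac\theta{\rho(I)}\Big\}.
\]
The grids are nested. Along the intervals containing a given point, $\rho(I)/\theta$ at least doubles when $\theta$ is halved. The sum of the minima along these intervals is therefore $O(1)$, and we integrate this bound against $\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{avg}]
For admissible $B$, decomposed as in Lemma \ref{decomp}, put
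\[
\rho_B=1_T\|R\|+\sum_\nt\big\|Q_{<d}(1_T\widetilde B_\nt)\big\|.
\]
Apart from the terms counted in $\rho_B$, the function $1_T\widetilde B$ consists of the pieces $Q_{\geqslant d}(1_T\widetilde B_\nt)$. Their $L^2$ norms are $O(\|\beta_\nt\|_{L^2})$. By \eqref{gamma}, it suffices to prove that $\|\rho_B\|_{L^1}\lesssim\delta$.

By hypothesis $K_j=1_T(B_j+O(b^2))$ with $B_j$ admissible. Let $\rho=\sum_j\rho_{B_j}+Cb^2$. By \eqref{gamma} we have $\|\rho\|_{L^1}\lesssim\delta(1+T^{1/2})<\infty$.

\emph{Step 1: The deviation in terms of $\rho$.} For any $G\in L^2(\cB)$,
\[
\Big\|\int_s^{s+L}Q_{\geqslant d}G\Big\|_{L^2_s}\lesssim\min\{|L|,d^{-1}\}\|G\|_{L^2}.
\]
Hence $\Lambda(t,s)\leqslant|\int_s^t\rho|+\Lambda'(t,s)$, where
\[
\|\Lambda'(s+L,s)\|_{L^2_s}\lesssim\mathfrak m(|L|):=\sum_\nt\theta^{3/2}\gamma_\nt\min\{|L|,d^{-1}\}.
\]
Since $\mathfrak m$ is increasing, Minkowski's inequality gives the same decomposition for $\overline\Lambda$, up to a constant. For $L>0$ we have
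\[
L^{-1/4}\mathfrak m(L)\sim\sum_\nu\nu^{-3/4}\sum_\theta\gamma_\nt\min\big\{(Ld)^{3/4},(Ld)^{-1/4}\big\}.
\]
By Young's inequality, the $\ell^2$ norm of this expression over any progression $L=L_1\theta^{-2}$ is at most $C\sum\nu^{-3/4}\gamma_\nu\lesssim\delta$.

Define
\[
\mathcal K_\theta(L)=\big\|\min\{1,\theta^{-1}\overline\Lambda(s+L,s)\}\big\|_{L^2_s}.
\]
Lemma \ref{count} and the preceding bound show that, for every real $L_1\neq0$,
\begin{equation}\label{K}
\Big(\sum_\theta\theta^3\mathcal K_\theta(L_1\theta^{-2})^2\Big)^{1/2}\lesssim|L_1|^{1/2}\|\rho\|_{L^1}^{1/2}+|L_1|^{1/4}\delta .
\end{equation}

\emph{Step 2: The time averages in terms of the deviation.} By Lemma \ref{decomp}(3), the average of $B_\nt$ along the free flow vanishes:
\[
\int\phi_d(L)\,e^{-iL|D|}B_\nt(s+L)e^{iL|D|}\,dL=0 .
\]
We subtract this from $U(s,0)(Q_{<d}\widetilde B_\nt)(s)U(0,s)$ and apply Lemma \ref{dev}. The result is
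\[
\|Q_{<d}\widetilde B_\nt(s)\|\lesssim\jb\nu\int|\phi_d(L)|\jb{dL}\,\beta_\nt(s+L)\min\{1,\theta^{-1}\overline\Lambda(s+L,s)\}\,dL .
\]
Integrate in $s$ using Cauchy--Schwarz, and substitute $L=k/(\nu\theta^2)$. Then sum in $\theta$ using Cauchy--Schwarz and \eqref{K}. By \eqref{gamma} we obtain
\begin{align*}
\sum_\nt\|Q_{<d}\widetilde B_\nt\|_{L^1}&\lesssim\sum_\nu\jb\nu\int\jb k^{-3}\sum_\theta\gamma_\nt\,\theta^{3/2}\mathcal K_\theta\Big(\frac k{\nu\theta^2}\Big)\,dk\\
&\lesssim\sum_\nu\jb\nu\gamma_\nu\big(\nu^{-1/2}\|\rho\|^{1/2}_{L^1}+\nu^{-1/4}\delta\big)\\
&\lesssim\delta\|\rho\|_{L^1}^{1/2}+\delta^2 .
\end{align*}

\emph{Step 3: Closing the estimate.} By Lemma \ref{time}(5) and \eqref{gamma}, inserting the cutoff $1_T$ costs $O(\delta)$. The term $R$ costs the same. Thus every admissible $B$ satisfies
\[
\|\rho_B\|_{L^1}\lesssim\delta+\delta\|\rho\|_{L^1}^{1/2}.
\]
Applying this to the $B_j$, and recalling that $\|\rho\|_{L^1}$ is finite, we get $\|\rho\|_{L^1}\lesssim\delta$. It follows that $\|\rho_B\|_{L^1}\lesssim\delta$ for every admissible $B$.
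\end{proof}

This completes the proofs of Theorems \ref{boot} and \ref{main}.

\section{The Einstein Equations}

\begin{proof}[Proof of Theorem \ref{einstein}]
At $t=0$ set $g_{00}=-1$, $g_{0j}=0$, $g_{ij}=\bar g_{ij}$ and $\partial_tg_{ij}=-2k_{ij}$. Determine $\partial_tg_{0\mu}$ from the wave coordinate condition. Then $\|\partial g(0)\|_{H^N}\lesssim\epsilon$. Let $u$ be the difference between $g$ and the Minkowski metric.

Theorem \ref{main} gives a global solution of (E). By the classical argument of Choquet-Bruhat (see \cite{LR}), the constraints imply that the coordinate condition propagates, so $g$ is a vacuum metric. Scattering and the decay of free waves give $\|u(t)\|_{L^\infty}\to0$.

It remains to prove completeness. Let $(t,x(t))$ be a future directed causal geodesic. Let $p^\alpha$ be the components of its affine tangent in an orthonormal frame which depends smoothly on the matrix $g$ and equals $\partial_\alpha$ when $u=0$. Since $p^0$ is comparable to the derivative of $t$ in the affine parameter, it suffices to show that
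\begin{equation}\label{red}
|\log p^0(T)-\log p^0(0)|\lesssim\epsilon
\end{equation}
uniformly in $T$. By approximation we may assume that $u$ comes from mollified data, so that the previous sections apply with $\delta\sim\epsilon$. We shall repeat the proof of Proposition \ref{avg} with numbers in place of operators.

Put $\mu=(-g(p,p))^{1/2}$ and
\[
\omega=-(p^1,\dots,p^n,\mu)/p^0\in S^n\subset\R^{n+1},
\]
and let $\omega'$ consist of the first $n$ components. By the geodesic equation, each component of $\dot\omega$, $\frac d{dt}\log p^0$ and $\dot x+\omega'$ has the form $B(t,x(t),\omega(t))+O(b^2)$. Here $B$ is a finite sum of products $a(t,x)P(\omega)$, with $a$ a component of $u$ or $\partial u$ and $P$ smooth.

Call these $2n+2$ functions of time $\widetilde K_j$. Outside $[0,T]$ set them equal to zero, and continue the curve as a straight line with constant $\omega$. Define $\Lambda$ and $\overline\Lambda$ as before.

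Decompose $B=R+\sum B_\nt$ as in Lemma \ref{decomp}. We now regard $\eta\in\R^n$ as a vector in $\R^{n+1}$, use the lattice $\theta\mathbb Z^{n+1}$, and replace $\omega(\xi)$ by $\omega$. The same proof shows that $\sup_{x,\omega}|R|$ has $L^1_t$ norm $O(\delta)$ and that $|B_\nt|\lesssim\beta_\nt$. Also
\[
\iota|\eta|-\eta\cdot\omega=\tfrac\iota2|\eta|\,|\iota\omega(\eta)-\omega|^2.
\]
Thus the function $t\mapsto B_\nt(t,x_0-t\omega',\omega)$ has spectrum in $|\tau|\geqslant10d$, for every fixed $x_0$ and $\omega$.

For the analogue of Lemma \ref{dev}, let $y=x(t)-x(s)+(t-s)\omega'(s)$. Replacing $\omega(t)$ by $\omega(s)$ in $B_\nt$ costs $O(\beta_\nt\Lambda(t,s)/\theta)$. Only $O(1)$ sectors then contribute, and their axes $e$ satisfy $|e-\omega(s)|\lesssim\theta$. By Bernstein's inequality, translating by $y$ costs $O(\beta_\nt\,\nu(|y\cdot e|+\theta|y|))$. Since $e\cdot\omega=1-\frac12|\omega-e|^2$,
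\[
|y\cdot e|+\theta|y|\lesssim\Lambda(t,s)+\Big|\int_s^t\big(\theta+\Lambda(r,s)\big)\Lambda(r,s)\,dr\Big|.
\]
This gives the bound of Lemma \ref{dev}. Steps 1--3 of the proof of Proposition \ref{avg} use nothing else, so $\|\widetilde K_j\|_{\cN}\lesssim\delta$. Lemma \ref{time}(2) now yields \eqref{red}. The past direction is the same.
\end{proof}

\section{The Counterexample in $(5+1)$ and Lower Dimensions}\label{s:counter}

In \eqref{bad}, the wave $u_1$ steers a ray and the wave $u_2$ amplifies whatever travels along it. Metrics that guide a beam were used for a different purpose by Smith and Tataru \cite{ST}. Here the metric must be built from a free wave of small energy.

\begin{proof}[Proof of Theorem \ref{counter}]
Put $c=1+u_1^2$. The rays of the linear equation for $u_3$ solve
\[
\dot x=c\,\omega,\qquad\dot\omega=-\nabla c+(\omega\cdot\nabla c)\omega,\qquad|\omega|=1.
\]
We use the standard consequence of geometric optics (see \cite{R,Sb}). High frequency beams concentrate on any given ray. Along it, their frequency changes at the logarithmic rate $O(|\partial c|)$, and the square root of their energy changes at the logarithmic rate $\partial_tu_2+O(|\partial c|)$. Hence, for $c\sim1$, the map $\partial u_3(0)\mapsto\partial u_3(T)$ has norm on $H^N$ at least
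\begin{equation}\label{amp}
C_N^{-1}\exp\int_0^T\big(\partial_tu_2-C_N|\partial c|\big)(t,x(t))\,dt .
\end{equation}
It suffices to make \eqref{amp} arbitrarily large, with free waves $u_1,u_2$ whose data have norm at most $\epsilon/3$.

\emph{Step 1: A lens.} Let $G$ be the $n$-th derivative of a smooth function supported in $[-1,1]$, with $G'(0)\neq0$. Let $\zeta\in C^\infty(S^{n-1})$ be supported in $|\sigma+e_1|<1/10$ and odd in $\sigma_2$, with $\int\sigma_2\zeta\neq0$. Define the free waves
\[
v_0(t,x)=\int_{S^{n-1}}G(t-x\cdot\sigma)\zeta(\sigma)\,d\sigma,\qquad v=(1+\partial_2)v_0 .
\]
Since $v_0$ is odd in $x_2$, both $v$ and $\partial_2v$ equal $\partial_2v_0$ on the line $x=te_1$. As $\partial_2v_0(0,0)\neq0$,
\[
c_0:=\int\partial_2(v^2)(t,te_1)\,dt=2\int(\partial_2v_0)^2(t,te_1)\,dt>0 .
\]
Consider any curve whose velocity stays within $1/10$ of $e_1$ and which passes within $1/10$ of the origin at $t=0$. Then $v$ vanishes near the curve for $|t|\geqslant2$.

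\emph{Step 2: Steering.} Fix a small $\delta>0$ and a large $M$. Let $\kappa\to0$, and put $K=\lfloor\delta/\kappa\rfloor$, $L=M\kappa^{-2}$ and $T=(K+1)L$. We take
\[
u_1=\sqrt\kappa\sum_{j=1}^Kv(t-jL,\,x-x_j).
\]
The ray starts from the origin in the direction $e_1$. The points $x_j$ are chosen inductively: $x_j$ is where the ray would be at time $jL$ if it continued straight on from time $jL-2$.

By the support property, the ray meets only the $j$-th lens when $|t-jL|\leqslant2$. At all other times it is a straight line of unit speed. Each lens changes the direction by $O(\kappa)$, so the velocity stays within $O(\delta)$ of $e_1$, which justifies the induction. Each lens lowers the second component of the direction by $\kappa(c_0+O(\delta))$. The directions $\omega_0,\dots,\omega_K$ of the straight segments therefore satisfy
\[
|\omega_j-\omega_k|\geqslant\tfrac12c_0\kappa|j-k|,
\]
and $\int_0^T|\partial c|\,dt\lesssim\delta$ along the ray.

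By Plancherel's theorem in polar coordinates, a wave $\int\partial_s^nG_0(t-x\cdot\sigma,\sigma)\,d\sigma$ has $H^k$ norm at most $C\|G_0\|_{L^2_\sigma(H^{k+n}_s)}$. For each $\sigma$, the profiles of different lenses have disjoint supports in $s$. Hence $\|\partial u_1(0)\|^2_{H^N}\lesssim\kappa K\leqslant\delta$. This is as small as required once $\delta$ is small.

\emph{Step 3: Amplification.} For $1<|\eta|<2$ let
\[
I(\eta)=\int_0^Te^{i(x(t)\cdot\eta-t|\eta|)}\,dt .
\]
On the $k$-th segment the phase is linear, with slope $-\frac12|\eta|\,|\omega(\eta)-\omega_k|^2$. Suppose that $|\omega(\eta)-\omega_j|\leqslant L^{-1/2}$. Then the $j$-th segment contributes at least $L/2$ in modulus. If $M$ is large, the $k$-th segment contributes $O(\kappa^{-2}|j-k|^{-2})$ for $k\neq j$. The lenses contribute $O(K)$. Thus $|I(\eta)|\geqslant L/4$ for $M$ large and $\kappa$ small.

These sets of $\eta$ are disjoint for different $j$. Since $n\leqslant5$,
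\[
\|I\|_{L^2}^2\gtrsim KL^{2-\frac{n-1}2}\geqslant K .
\]
Take
\[
u_2=\operatorname{Re}\int i|\eta|^{-1}e^{i(x\cdot\eta-t|\eta|)}a(\eta)\,d\eta,
\]
where $a\in C_c^\infty(\{1<|\eta|<2\})$ is close in $L^2$ to a small multiple of $\epsilon\overline I/\|I\|_{L^2}$. Then the data of $u_2$ have norm at most $\epsilon/3$, and
\[
\int_0^T\partial_tu_2(t,x(t))\,dt=\operatorname{Re}\int aI\,d\eta\gtrsim\epsilon K^{1/2}.
\]
Since $K\to\infty$ as $\kappa\to0$, the quantity \eqref{amp} is unbounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CCL} Y. Choquet-Bruhat, P. Chru\'sciel and J. Loizelet, \emph{Global solutions of the Einstein--Maxwell equations in higher dimensions}, Class. Quantum Grav. 23 (2006).

\bibitem{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.

\bibitem{CM} R. Coifman and Y. Meyer, \emph{Au del\`a des op\'erateurs pseudo-diff\'erentiels}, Ast\'erisque 57 (1978).

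\bibitem{GLY} M. Gao, J. Li and H. Yin, \emph{Long time smooth solutions of 3D cubic quasilinear wave systems with small weakly decaying initial data}, arXiv:2604.17683.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{HKM} T. Hughes, T. Kato and J. Marsden, \emph{Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity}, Arch. Rational Mech. Anal. 63 (1977).

\bibitem{K80} S. Klainerman, \emph{Global existence for nonlinear wave equations}, Comm. Pure Appl. Math. 33 (1980).

\bibitem{K85} S. Klainerman, \emph{Uniform decay estimates and the Lorentz invariance of the classical wave equation}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{KP} S. Klainerman and G. Ponce, \emph{Global, small amplitude solutions to nonlinear evolution equations}, Comm. Pure Appl. Math. 36 (1983).

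\bibitem{LR} H. Lindblad and I. Rodnianski, \emph{The global stability of Minkowski space-time in harmonic gauge}, Ann. of Math. 171 (2010).

\bibitem{MS} J. Metcalfe and C. Sogge, \emph{Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods}, SIAM J. Math. Anal. 38 (2006).

\bibitem{M} G. M\'etivier, \emph{Para-differential calculus and applications to the Cauchy problem for nonlinear systems}, Edizioni della Normale, Pisa, 2008.

\bibitem{P} V. Peller, \emph{Hankel operators in the perturbation theory of unitary and self-adjoint operators}, Funct. Anal. Appl. 19 (1985).

\bibitem{R} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, MAA Stud. Math. 23 (1982).

\bibitem{Sb} J. Sbierski, \emph{Characterisation of the energy of Gaussian beams on Lorentzian manifolds: with applications to black hole spacetimes}, Anal. PDE 8 (2015).

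\bibitem{Sh82} J. Shatah, \emph{Global existence of small solutions to nonlinear evolution equations}, J. Differential Equations 46 (1982).

\bibitem{Sh85} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{SW} D. Shen and J. Wan, \emph{Sharp decay and regularity thresholds for Minkowski stability in spherical symmetry}, arXiv:2611.34283.

\bibitem{ST} H. Smith and D. Tataru, \emph{Sharp counterexamples for Strichartz estimates for low regularity metrics}, Math. Res. Lett. 9 (2002).

\bibitem{S} J. Sterbenz, \emph{Global regularity for general non-linear wave equations I. $(6+1)$ and higher dimensions}, Comm. Partial Differential Equations 29 (2004).

\bibitem{T} D. Tataru, \emph{On the equation $\Box u=|\nabla u|^2$ in $5+1$ dimensions}, Math. Res. Lett. 6 (1999).

\bibitem{W} C. Wang, \emph{Sharp local well-posedness for quasilinear wave equations with spherical symmetry}, J. Eur. Math. Soc. 25 (2023), 4459--4520.

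\bibitem{ZZ} Z. Zhang and Y. Zhou, \emph{Non-time-decaying global classical solutions to nonlinear wave equations in 3D under the null condition}, arXiv:2608.29500.

\end{thebibliography}

\end{document}
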